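\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{de}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tr}{\operatorname{tr}}

\title{H\"older Continuity and Harnack's Inequality for Doubly Nonlinear
Equations in Non-divergence Form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We prove the Krylov--Safonov estimates for the equation
$$\dd_t\bigl(|u|^{q-1}u\bigr)=|\nabla u|^{p-2}\sum a_{ij}(x,t)\,u_{x_ix_j},
\qquad p>1,\ q>0,$$
with uniformly elliptic coefficients that have no regularity. In terms of
$n,p,q$ and the pointwise ratio of the eigenvalues of $(a_{ij})$, we determine
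exactly when viscosity solutions of arbitrary sign obey a H\"older estimate,
and exactly when the non-negative ones obey the intrinsic Harnack Inequality.
For Trudinger's exponent $q=p-1$ both always hold.
\end{abstract}

{\small \textsf{AMS Classification 2020}: 35B65, 35D40, 35K55, 35K65, 35K67}

\section{Introduction}

Our subject is the doubly nonlinear equation in non-divergence form
\begin{equation}\label{main}
\dd_t\bigl(|u|^{q-1}u\bigr)=|\nabla u|^{p-2}\tr\bigl(A(x,t)D^2u\bigr),
\qquad p>1,\ q>0.
\end{equation}
All we know about the symmetric $n\times n$ matrix $A(x,t)$ is that it lies in
$$\cA=\{A:\ \lambda I\le A\le\Lambda I,\quad
\lambda_{\max}(A)\le H\lambda_{\min}(A)\},$$
where $0<\lambda\le\Lambda$ and $H\ge1$. The choice $H=\Lambda/\lambda$ is
plain uniform ellipticity. Trudinger's Equation \cite{T} is obtained with
$q=p-1$ and $A=I+(p-2)|\nabla u|^{-2}\nabla u\otimes\nabla u$.

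For $p=2$, $q=1$, Krylov and Safonov \cite{KS} proved a H\"older estimate and
Harnack's Inequality. We ask what remains of their theorem when $q\ne1$, so
that constants cannot be subtracted from solutions and the equation changes
its character on the zero set. The answer depends on three numbers:
$$\sigma=\bigl((n-1)H-1\bigr)^+,\qquad
d_-=\min\{2-p,\,q+1-p\},\qquad d_+=\max\{2-p,\,q+1-p\}.$$
A constant is \emph{universal} if it depends only on
$n,p,q,\lambda,\Lambda,H$. We write $Q_r=B_r\times(-r^p,0)$. Solutions are
continuous viscosity solutions in the sense of Definition \ref{visc}.

\begin{thm}\label{holder}
Assume that $d_-\ge0$ or that $\sigma d_+\le p$. There are universal
$\alpha,C>0$ such that every solution in $Q_1$ with $|u|\le1$, of arbitrary
sign, satisfies
$$|u(x,t)-u(y,s)|\le C\bigl(|x-y|+|t-s|^{1/p}\bigr)^{\alpha}
\quad\text{in } Q_{1/2}.$$
\end{thm}

No restriction on the ellipticity is left when $(p-2)(p-1-q)\ge0$. This covers
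Trudinger's exponent for every $p>1$, and the porous medium and fast diffusion
exponents $p=2$, $q>0$.

\begin{thm}\label{harnack}
Assume that $\sigma(q+1-p)<p$. There are universal $R,T,C$ with the following
property. Let $u(x_0,t_0)>0$ and $\theta=u(x_0,t_0)^{q+1-p}$. If $u\ge0$ is a
solution in $B_{Rr}(x_0)\times(t_0-\theta r^p,\,t_0+2T\theta r^p)$, then
$$u(x_0,t_0)\le C\inf_{B_r(x_0)}u(\cdot,t_0+T\theta r^p).$$
\end{thm}

For $q=p-1$ the assumption is void and $\theta=1$. Thus Trudinger's Harnack
Inequality does not need the divergence structure. Neither theorem can be
extended to other values of $n,p,q,H$.

\begin{thm}\label{sharp}
Fix $n,p,q,H$. If the assumption of Theorem \ref{holder} fails, then for
suitable $\lambda,\Lambda$ there is a solution $0\le u\le1$ in $Q_1$ which is
not uniformly continuous in $Q_{1/2}$. If the assumption of Theorem
\ref{harnack} fails, then for suitable $\lambda,\Lambda$ its conclusion is
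false for all $R,T,C$.
\end{thm}

The method comes from Lindqvist, Parviainen and Siltakoski \cite{LPS}. They
describe the zero set of a non-negative viscosity supersolution of Trudinger's
Equation by an ``$x$-expansion'' followed by a ``$t$-expansion'' of positivity.
The former rests on the observation that a barrier with $\Delta_p\omega>0$ is
still a subsolution after it has been lowered by a constant. We make the two
expansions quantitative, above an arbitrary level and across the zero set. It
turns out that \emph{either one} suffices for Theorem \ref{holder}: the
condition $d_-\ge0$ gives the $x$-expansion, and otherwise $\sigma d_+\le p$
gives the $t$-expansion. A barrier also replaces the stacked covering argument
of Krylov and Safonov. It is a subsolution only where it is small, so it can be
stopped only at a level where the measure estimate applies.

In non-divergence form, the theorem of \cite{KS} was extended to viscosity
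solutions by Wang \cite{W}. The closest earlier results are those of Arya and
Julin \cite{AJ}, who proved the Harnack and H\"older estimates for $q=1$,
$p>2$, and of Chang-Lara and Santos \cite{CS}, who proved the H\"older estimate
for non-negative solutions of equations of porous medium type. See \cite{KuS}
for a model operator with $q=1$, and \cite{BM} for a strong minimum principle
for equations of Trudinger type. Our concern is $q\neq1$, although the proofs
do not exclude $q=1$. As far as we know, neither estimate was available for
rough coefficients when $q=p-1\ne1$, and no H\"older estimate was available for
sign-changing solutions with any $q\ne1$.

For the divergence form we refer to \cite{T,BDL,BDGLS}. There the exact range
of H\"older continuity has just been found by Cassanello, Henriques, Kurki
Sch\"atzler and Liao \cite{CHKL}. Their critical curves are what
$\sigma d_+=p$ becomes for $\sigma=(n-p)/(p-1)$. Their proof uses energy
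estimates and retention of mass, which \eqref{main} does not have. The profile
in our first counterexample is theirs.

\section{Definitions and Basic Properties}

Let $p'=p/(p-1)$ and $\beta(u)=|u|^{q-1}u$. The letters $c,C$ denote positive
constants, universal unless we say otherwise, and $a\asymp b$ means
$ca\le b\le Ca$. A symmetric matrix is split as $X=X^+-X^-$. As usual,
\eqref{main} is replaced by inequalities for the extremal operator
$$\cL\phi=|\nabla\phi|^{p-2}\min_{A\in\cA}\tr(AD^2\phi).$$
A function $\phi$ \emph{touches} $u$ at $z_0=(x_0,t_0)$ if $\phi(z_0)=u(z_0)$
and $\phi\le u$ at all nearby points with $t\le t_0$. Thus touching is always
from below.

\begin{de}\label{visc}
A continuous function $u$ is a \emph{supersolution} if the following holds at
every point $z$ and for every $\phi\in C^2$.
\begin{enumerate}
\item[(i)] If $u(z)\ne0$, $\nabla\phi(z)\ne0$ and $\phi$ touches $u$ at $z$,
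then $\beta'(u)\phi_t\ge\cL\phi$ at $z$.
\item[(ii)] If $u(z)\ne0$ and $\phi=\phi(t)$ touches $u$ at $z$, then
$\phi_t\ge0$ at $z$.
\item[(iii)] If $u(z)=0$, $\nabla\phi(z)\ne0$ and $\kappa>0$, then
$\phi+\kappa\phi^+$ does not touch $u$ at $z$.
\end{enumerate}
We call $u$ a \emph{solution} if $u$ and $-u$ are supersolutions.
\end{de}

\noindent\textbf{Remark.}
\begin{enumerate}
\item At the zeros we only forbid convex corners. This is automatic if $u$ is
differentiable in $x$ there. Some condition is needed, as $u=|x_1|$ shows.
\item For $q\ge1$ the customary viscosity supersolutions (those of \cite{OS}
if $p<2$) satisfy (i)--(iii). Indeed, the times $t>t_0$ may be ignored, as one
sees by subtracting $\e/(t_0-t)$ from the test function, cf.\ \cite{J}. If
$\phi+\kappa\phi^+$ touched at a zero, so would $(1+\kappa/2)\phi+j\phi^2$,
which violates the differential inequality for large $j$.
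\end{enumerate}

\begin{lem}\label{zeros}
If $q\ge1$, then (i) holds at the zeros of a supersolution, too.
\end{lem}

\begin{proof}
We may assume that the touching at $z$ is strict. For small $\kappa>0$, let
$z_\kappa$ minimize $u-\kappa u^+-\phi$ over a small closed cylinder
$z+\overline{Q_r}$. Then $z_\kappa\to z$ as $\kappa\to0$, and
$\psi+\frac{\kappa}{1-\kappa}\psi^+$ touches $u$ at $z_\kappa$, where
$\psi=\phi+\text{const}$. By (iii), $u(z_\kappa)\ne0$. Apply (i) at $z_\kappa$
and let $\kappa\to0$, using the continuity of $\beta'$.
\end{proof}

Our barriers behave like $-|x|^{p'}$ on their axis. There we use a familiar
device from the theory of singular equations, cf.\ \cite{OS}.

\begin{lem}[\textsf{Vertex}]\label{vertex}
Let $w$ be continuous near $(x_0,t_0)$. Suppose that every $C^2$ function
touching $w$ near this point satisfies
$\phi_t\ge-K|\nabla\phi|^{p-2}\tr(D^2\phi)^-$ if $\nabla\phi\ne0$, and
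$\phi_t\ge0$ if $\phi=\phi(t)$. If $h\in C^2$, $S>0$ and $h(t)-S|x-x_0|^{p'}$
touches $w$ at $(x_0,t_0)$, then $h'(t_0)\ge-C(n,p)KS^{p-1}$.
\end{lem}

\begin{proof}
Put $\psi_y=h(t)-(t-t_0)^2-2S|x-y|^{p'}$, and let $M(y)$ be the minimum of
$w-\psi_y$ over a small cylinder $(x_0,t_0)+\overline{Q_r}$. The minimum points
tend to $(x_0,t_0)$ as $y\to x_0$. For $x\ne y$ we have
$|\nabla\psi_y|^{p-2}|D^2\psi_y|=C(n,p)S^{p-1}$. Hence we are done if minimum
points with $x\ne y$ occur for $y$ arbitrarily close to $x_0$. Otherwise
$M(y')\le M(y)+2S|y-y'|^{p'}$ for all $y,y'$ near $x_0$. Since $p'>1$, it
follows that $M\equiv M(x_0)=0$ there. Then $h(t)-(t-t_0)^2$ touches $w$, and
$h'(t_0)\ge0$.
\end{proof}

\paragraph{Scaling.} For a supersolution $u$, a level $\mu\in\R$ and
$k,r,\tau>0$, set
\begin{equation}\label{scale}
v(x,t)=\frac{u(x_0+rx,\,t_0+\tau t)-\mu}{k},\qquad
b(\xi)=\frac{k^{2-p}r^p}{\tau}\,\beta'(\mu+k\xi).
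\end{equation}
For functions touching $v$, the inequality in (i) reads $b(v)\phi_t\ge\cL\phi$.
If $\mu=0$ and $\tau=k^{q+1-p}r^p$, then $v$ is again a supersolution. In
general the natural time scale is $\tau=\theta_\mu(k)r^p$, where
$$\theta_\mu(k)=(|\mu|+k)^{q-1}k^{2-p}.$$
Since $h\le(|\mu|+hk)/(|\mu|+k)\le1$ for $0<h\le1$, we have
\begin{equation}\label{theta}
h^{d_+}\le\frac{\theta_\mu(hk)}{\theta_\mu(k)}\le h^{d_-}\qquad(0<h\le1).
\end{equation}

\paragraph{Bending a Supersolution.} The convexity that a barrier needs at low
levels can be built into the unknown, once and for all. Let $K\ge1$. We say that
$w$ has \emph{property} (P) in an open set if the $C^2$ functions touching it
there satisfy
\begin{equation}\tag{P}
\begin{cases}
\phi_t\ge|\nabla\phi|^{p-2}\bigl(K^{-1}\tr(D^2\phi)^+-K\tr(D^2\phi)^-\bigr)
&\text{if }\nabla\phi\ne0,\\
\phi_t\ge0&\text{if }\phi=\phi(t).
\end{cases}
\end{equation}

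\begin{de}
A continuous function $w\ge0$ belongs to the class $\cS$ if it has property
{\rm(P)} in $\{\frac14<w<1\}$, and if
\begin{equation}\label{eik}
(\phi_t)^++K|\nabla\phi|^{p-2}\tr(D^2\phi)^-\ge K^{-1}|\nabla\phi|^p
\end{equation}
whenever $\phi\in C^2$ touches $w$ at a point where $w<1$ and $\nabla\phi\ne0$.
\end{de}

The class is invariant under translations and under $(x,t)\mapsto(rx,r^pt)$. An
interplay between an elliptic and an eikonal regime is also used in \cite{CS}.

\begin{lem}\label{bend}
There are universal $K$ and $L\ge4$ with the following property. Let $u\ge\mu$
be a supersolution, and call $k>0$ \emph{good} if $k\notin(|\mu|/2,\,2L|\mu|)$.
For good $k$ let $v(x,t)=\bigl(u(x,\theta_\mu(k)t)-\mu\bigr)/k$. Then there is
$w\in\cS$ such that
$$\{w\ge1\}=\{v\ge1\}\qquad\text{and}\qquad v\ge\tfrac4L\min\{w,1\}.$$
\end{lem}

\begin{proof}
Here $b(\xi)=\beta'(a_1+a_2\xi)$ with $a_2>0$ and $|a_1|+a_2=1$. Treating
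$a_2\ge\frac14$ and $a_2<\frac14$ separately, we see that
$\int_{-1}^1b\le C$. The zero level of $u$ is $v=\xi_*=-\mu/k$. Define, for
$\xi\ge-1$,
$$G(\xi)=1+\mathbf 1_{\{\xi>\xi_*\}}+\int_{-1}^{\xi}(1+b),\qquad
g(\xi)=\gamma_0\int_0^\xi G^{-1/(p-1)},$$
with $\gamma_0$ chosen so that $g(1)=1$. Put $w=g(v)$ and $f=g^{-1}$. As
$1\le G\le C$ on $[-1,1]$, we have $\gamma_0\asymp1$ and $f'\asymp1$ on
$[g(-1),1]$. Fix a universal $L\ge4$ with $f'\ge4/L$. The function $f$ is
convex, it has a corner at $g(\xi_*)$, and elsewhere it is $C^2$ with
$$(p-1)(f')^{p-2}f''=\gamma_0^{1-p}\bigl(1+b(f)\bigr)f'.$$

Let $\phi$ touch $w$ at a point where $w<1$ and $\nabla\phi\ne0$. Then
$f(\phi)$ touches $v$. A convex function lies above its one-sided tangents, so
(iii) shows that $v\ne\xi_*$ at this point. By (i),
$$b(v)f'\phi_t\ge(f')^{p-1}\cL\phi+\lambda(f')^{p-2}f''|\nabla\phi|^p,$$
and therefore
\begin{equation}\label{bent}
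b(v)\phi_t\ge(f')^{p-2}\cL\phi+c\bigl(1+b(v)\bigr)|\nabla\phi|^p.
\end{equation}
Division by $1+b(v)$ gives \eqref{eik}. Where $\frac14<w<1$ we have
$1/L<v<1$. Since $k$ is good, $|\mu+kv|\asymp|\mu|+k$ there, that is,
$u\ne0$ and $b(v)\asymp1$. Now (P) follows from \eqref{bent} and (ii).
\end{proof}

\paragraph{A Barrier.} Fix $S_0\ge1$ so large that
\begin{equation}\label{steep}
K^{-1}(S_0/2)^p>S_0+2nKS_0^{p-1}.
\end{equation}
Fix a function $F\in C[0,\infty)\cap C^2(0,\infty)$ with $F'<0$ on $(0,\infty)$
and
$$F(\rho)=\tfrac34-\rho^{p'}\ \text{ near }\rho=0,\qquad
F(\rho)=S_0(1-\rho)\ \text{ wherever }F(\rho)\le\tfrac12.$$
Then $F\ge\frac12$ on $[0,\frac12]$, and $|F'|^{p-2}(|F''|+|F'|/\rho)$ is
bounded on $(0,1]$.

\begin{lem}\label{barrier}
Let $\phi=a(t)F\bigl(|x-y|/r(t)\bigr)$, where $a$ and $r>0$ are smooth,
$\frac12\le a\le1$, $a'\le0$ and $0\le r'\le r^{1-p}$. If $\phi$ touches
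$w\in\cS$, then $F>\frac12$ at the touching point.
\end{lem}

\begin{proof}
Otherwise $0\le F\le\frac12$ there, because $w\ge0$. Then $r/2\le|x-y|\le r$ and
$$\phi_t\le S_0r^{-p},\qquad|\nabla\phi|=\frac{aS_0}{r},\qquad
|\nabla\phi|^{p-2}\tr(D^2\phi)^-\le2nS_0^{p-1}r^{-p}.$$
Thus \eqref{eik} contradicts \eqref{steep}.
\end{proof}

\section{Positivity in Measure gives Pointwise Positivity}

The first lemma is a version of the basic measure estimate in
\cite[Section 3]{AJ}, where Savin's sliding paraboloids \cite{S} are replaced
by $|x-y|^{p'}$. We give a proof that fits our definition.

\begin{lem}\label{measure}
Let $v\in C(\overline{Q_1})$ be non-negative and have property {\rm(P)} in
$Q_1\cap\{v<1\}$. If $v(0,0)\le\frac23$, then
$|Q_1\cap\{v<1\}|\ge\nu=\nu(n,p,K)>0$.
\end{lem}

\begin{proof}
Pick $t_1\in(-\frac14,0)$ with $v(0,t_1)<0.7$. The inf-convolutions of $v$ in
$(x,t)$ are non-negative and semiconcave, increase uniformly to $v$, and
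inherit (P) where they are below $1$, on compact subsets of $Q_1$. We may
therefore assume that $v$ is semiconcave near
$\overline{B_{3/4}}\times[-\frac34,t_1]$, provided that we estimate the measure
of $\{v<0.9\}$ in this cylinder. For $|y|\le\frac1{20}$ let
$$m(y,t)=\min_{|x|\le3/4}\bigl\{v(x,t)+|2(x-y)|^{p'}\bigr\}.$$
This is a Lipschitz function, $m\ge0$ and $m(y,t_1)<0.8$. Where $m<0.9$, every
minimizer $x$ is an interior point with $v(x,t)<0.9$.

If $h(t)$ touches $m(y,\cdot)$ at a time when $m<0.9$, then
$h(t)-|2(x-y)|^{p'}$ touches $v$. Thus $h'\ge-C$, by (P) or by Lemma
\ref{vertex}. Consequently $m_t\ge-C$ for a.e.\ such time. Let
$t_2\ge-\frac34$ be the least time for which $m(y,\cdot)<0.9$ on $(t_2,t_1]$.
Either $m(y,t_2)=0.9$ or $t_2=-\frac34$, and in both cases
$$\int_{t_2}^{t_1}(m_t-2)\,dt\le-0.1.$$
The integrand is at least $-C-2$. By Fubini's theorem, the set
$\Sigma=\{(y,t):m<0.9,\ m_t\le2\}$ has measure at least $c$.

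It remains to show that the slices satisfy
$|\Sigma_t|\le C|\{v(\cdot,t)<0.9\}|$ for a.e.\ $t$. By Alexandrov's theorem we
may assume that $v$ is twice differentiable at $(x,t)$ for a.e.\ $x$. The
points $y\in\Sigma_t$ that are their own minimizers lie in
$\{v(\cdot,t)<0.9\}$. Let $X\subset\{v(\cdot,t)<0.9\}$ consist of the
minimizers belonging to the other points of $\Sigma_t$. On $X$ the gradient
$\nabla v\ne0$ exists, and
$$y=Y(x)=x+c_p|\nabla v|^{p-2}\nabla v.$$
At the points of $X$ with $|x-y|>1/j$, the function $v(\cdot,t)$ is touched
from both sides by paraboloids of bounded opening. Hence $\nabla v$ and $Y$ are
Lipschitz on this part of $X$, for each $j$. At a.e.\ point of $X$ we have
$v_t=m_t\le2$, and minimality gives $|\nabla v|^{p-2}D^2v\ge-CI$. Then (P)
yields $|\nabla v|^{p-2}|D^2v|\le C$, so that $|\det DY|\le C$. The area
formula gives $|Y(X)|\le C|X|$.
\end{proof}

Next we let a barrier grow out of every point of a superlevel set. A barrier
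that is stopped leaves a definite amount of measure between two levels. As in
De Giorgi's method, there is not room for this at many levels.

\begin{lem}[\textsf{Clustering}]\label{cluster}
For every $\alpha_0>0$ there is $\kappa\in(0,1)$, depending only on $\alpha_0$
and universal constants, with the following property. Let $u\ge\mu$ be a
supersolution in a bounded open set $D$, and let $E\subset D\cap\{u\ge\mu+k\}$
satisfy $|E|\ge\alpha_0|D|$. Then there are $h\in[\kappa k,k]$ and $(y,s)\in E$
such that
$$u(x,t)\ge\mu+\frac hL\quad\text{for}\quad|x-y|\le\frac{r(t)}2,\qquad
r(t)=\Bigl(\frac{t-s}{\theta_\mu(h)}\Bigr)^{1/p},$$
at every time $t>s$ for which the paraboloid
$\{(x,t'):|x-y|\le r(t'),\ s\le t'\le t\}$ lies in $D$.
\end{lem}

\begin{proof}
At least $J$ of the levels $h=kL^{-j}$, $0\le j\le J+1$, are good. The sets
$W=D\cap\{h/L<u-\mu<h\}$ are disjoint, so $|W|\le|D|/J$ for some good $h$. Take
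the function $w$ of Lemma \ref{bend} for this level. We use its time variable,
which does not change ratios of measures. Then $w\ge1$ on $E$ and
$\{\frac14<w<1\}\subset W$.

Suppose that the conclusion fails for every $(y,s)\in E$. For such a point
consider
$$\phi(x,t)=F\bigl(|x-y|/(t-s)^{1/p}\bigr).$$
It is negative outside the paraboloid and at most $\frac34$ inside, so $\phi<w$
for small $t-s$. This cannot continue as long as the paraboloid stays in $D$,
since $w\ge\frac12$ implies $u\ge\mu+h/L$. Let $z_1=(x_1,s+r^p)$ be a first
touching point. By Lemma \ref{barrier}, $\frac12<\phi(z_1)\le\frac34$. Hence
$w\ge\phi>\frac14$ in $z_1+\overline{Q_{\delta r}}$ for a universal $\delta$,
and this cylinder lies in the paraboloid. Lemma \ref{measure}, applied there to
$(4w-1)/3$, gives
$$|W\cap\mathcal B|\ge c|\mathcal B|,\qquad
\mathcal B=B_r(y)\times(s-r^p,s+r^p).$$
Here $\mathcal B$ is a ball centred at $(y,s)$ in the metric
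$\max\{|x-y|,|t-s|^{1/p}\}$. Vitali's covering lemma yields
$|E|\le C|W|\le C|D|/J$. This is false for $J>C/\alpha_0$, and we take
$\kappa=L^{-J-1}$.
\end{proof}

\section{Expansion of Positivity}

In this section $u\ge\mu$ is a supersolution in a cylinder. Conclusions are
asserted for those times at which $u$ is defined. No constant depends on $\mu$.

\begin{lem}[\textsf{One step}]\label{step}
There are universal $c_0,\delta_0\in(0,1)$ and a time
$\Delta=\Delta(\mu,k,r)\asymp\theta_\mu(k)r^p$ with the following property. If
the base of the cylinder contains $B_{2r}(y)$ and $u\ge\mu+k$ on
$\overline{B_r}(y)\times\{s\}$, then
$$u\ge\mu+c_0k\quad\text{on}\quad\overline{B_{r/2}}(y)\times[s,s+\Delta]
\quad\text{and on}\quad\overline{B_{(1+\delta_0)r}}(y)\times\{s+\Delta\}.$$
\end{lem}

\begin{proof}
If $k$ is not good, then $k/(4L)$ is. By \eqref{theta} we may thus assume that
$k$ is good. After Lemma \ref{bend} and a scaling, we have $w\in\cS$ with
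$w\ge1$ on $\overline{B_1}\times\{0\}$. For $0\le t\le\tau_0\le1$ let
$$\phi=\Bigl(1-\frac t{2\tau_0}\Bigr)F\Bigl(\frac{|x|}{(1+t)^{1/p}}\Bigr).$$
Initially $\phi<w$. At a first touching point, $F>\frac12$ by Lemma
\ref{barrier}. So $\frac14<w<1$ and $\phi_t\le C-1/(4\tau_0)$ there. But (P),
or Lemma \ref{vertex} if $x=0$, gives $\phi_t\ge-C$. The constants do not
depend on $\tau_0$, so there is no touching for a small universal $\tau_0$. The
claim follows from $w\ge\phi$, with $1+2\delta_0=(1+\tau_0)^{1/p}$.
\end{proof}

We can repeat the step with a fixed radius, moving the centre by at most
$\delta_0r$ each time. If $|y'-y|\le N\delta_0r$ and the base contains the
$2r$-neighbourhood of the segment $[y,y']$, then
\begin{equation}\label{chain}
u\ge\mu+c_0^Nk\quad\text{on }\overline{B_r}(y')\times\{s+\Delta_N\},\qquad
\Delta_N=\sum_{i=0}^{N-1}\Delta(\mu,c_0^ik,r).
\end{equation}

\begin{lem}[$x$-\textsf{expansion}]\label{xexp}
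Suppose that $\theta_\mu(h)\le\Theta$ for $0<h\le k$, that the base contains
$B_{R+2r}(y)$, and that $u\ge\mu+k$ on
$\overline{B_r}(y)\times[t-\tau\Theta,t]$. Then $u(\cdot,t)\ge\mu+\eta k$ in
$\overline{B_R}(y)$, where $\eta=\eta(r,R,\tau)>0$.
\end{lem}

\begin{proof}
Use \eqref{chain} with a radius $r_1\le r$ and
$N=\lceil R/(\delta_0r_1)\rceil$. Since $p>1$, we have
$\Delta_N\le CNr_1^p\Theta\le\tau\Theta$ for small $r_1$. Start the chain at
the time $t-\Delta_N$.
\end{proof}

\paragraph{Fast Diffusion.} If $\theta_\mu(h)$ behaves like $h^d$ with $d>0$,
the durations of repeated steps have a finite sum, and positivity may be lost
in finite time. The next lemma prevents this when $\sigma d\le p$. We use a
lowered barrier of Barenblatt type. The logarithm needed for $\sigma d=p$ is
suggested by the critical fast diffusion equation, cf.\ \cite{GPV}.

\begin{lem}\label{tail}
Let $d\in\{2-p,\,q+1-p\}$ be positive, $\sigma d\le p$, and $\bar q=p-1+d$.
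There is a universal $R_0$ with the following property. Let $v\ge0$ and $b$ be
as in \eqref{scale}, with $v$ defined near $\overline{B_R}\times[0,T]$,
$T\ge1$, and $v\ge1$ on $\overline{B_{R_0}}\times[0,1]$. Assume that for some
$\Gamma\ge1$ and $\e\ge0$
\begin{equation}\label{bbounds}
\begin{cases}
b(\xi)\le\Gamma(\xi+\e)^{\bar q-1}&\text{for }0<\xi<1,\\
b(\xi)\ge\Gamma^{-1}\xi^{\bar q-1}\ \text{ and }\ \mu+k\xi\ne0
&\text{for }2\e<\xi<1.
\end{cases}
\end{equation}
If $\e=0$, assume also that $\mu=0$ and $v(\cdot,0)>0$ in $\overline{B_R}$.
\begin{enumerate}
\item[(a)] Let $T\le T_0$. If $R$ is large and $\e$ is small, in terms of
$\Gamma$ and $T_0$, then $v\ge\eta(\Gamma,T_0)>0$ in $B_{R_0}\times[0,T]$.
\item[(b)] Let $\sigma d<p$ and $\e=0$. There are $\gamma\ge1$, $c$ and $C$,
depending on $\Gamma$, such that $v(x,T)\ge c\,T^{(1-\gamma p)/d}$ for
$|x|\le T^\gamma$, provided that $R\ge CT^\gamma$.
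\end{enumerate}
\end{lem}

\begin{proof}
With parameters $0<a<1\le\gamma$, choose
$$\ell(\varrho)=\log\varrho,\ \ \rho(t)=\exp(1+t^\gamma)\ \text{ in (a)};
\qquad\ell\equiv1,\ \ \rho(t)=1+t^\gamma\ \text{ in (b)}.$$
In both cases $t\rho'/\rho\ge\frac\gamma2\ell(\rho)$ for $t\ge1$. Writing
$r=|x|$ in this proof, put
$$\varrho=(r^{p'}+\rho^{p'})^{1/p'},\quad\zeta=(\rho/\varrho)^{p'},\quad
\omega=\Bigl(\frac{at}{\varrho^p\ell(\varrho)}\Bigr)^{1/d},\quad
\omega_R=\Bigl(\frac{at}{R^p\ell(R)}\Bigr)^{1/d}.$$
Note that $\omega^d\le a<1$. Our barrier is $\phi=\omega-\omega_R-\e$. From now
on $\ell$ alone means $\ell(\varrho)$.

\emph{The derivatives.} Let $m=-\varrho\,\dd_\varrho\log\omega$. It equals
$(p+1/\ell)/d$ in (a) and $p/d$ in (b). Thus $m\asymp1$, $m$ does not increase
with $\varrho$, and $m-\sigma\ge c/\ell$. From
$\omega_r=-m\omega r^{p'-1}\varrho^{-p'}$ and $r\varrho_r/\varrho=1-\zeta$ we
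get
\begin{equation}\label{radial}
\frac{|\omega_r|^{p-1}}r=\frac{(m\omega)^{p-1}}{\varrho^p}
=m^{p-1}\frac{\ell\,\omega^{\bar q}}{at},\qquad
\frac{r\omega_{rr}}{|\omega_r|}\ge m+1-(m+p')\zeta,
\end{equation}
with equality when $\ell\equiv1$. If $A\in\cA$ and
$a_r=\langle Ax,x\rangle/r^2$, then $\tr A-a_r\le(\sigma+1)a_r$. Hence
$$\tr(AD^2\omega)\ge a_r\frac{|\omega_r|}{r}\bigl(m-\sigma-(m+p')\zeta\bigr).$$
We obtain, with universal $0<c_1\le C_1$,
\begin{equation}\label{Lphi}
\cL\phi\ge\frac{\omega^{\bar q}}{at}(c_1-C_1\ell\zeta)\quad(x\ne0),\qquad
\phi_t=\frac{\phi+\e}{t\,d}-m\zeta\omega\frac{\rho'}\rho.
\end{equation}

\emph{Inner points.} Call a point \emph{inner} if $\ell\zeta\ge c_1/(2C_1)$.
The axis $x=0$ consists of inner points. At an inner point
$\varrho\le C\rho\,\ell(\varrho)\le C\rho\sqrt\varrho$, and so
$\varrho\le C\rho^2$. Therefore
\begin{equation}\label{inner}
\ell(\varrho)\le C\ell(\rho),\qquad\varrho\le C\rho\,\ell(\rho).
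\end{equation}
For $t\le1$ the inner points lie in a universal ball, which defines $R_0$. Once
$a$ and $\gamma$ are fixed, we take $R$ so large and $\e$ so small that
\begin{equation}\label{room}
\omega_R+3\e\le\omega/2
\end{equation}
for $1\le t\le T$, at all inner points and at all points named in the
conclusion. In (b) these points satisfy $\varrho\le CT^\gamma$, so
$R\ge CT^\gamma$ suffices. It remains to choose $a$ and $\gamma$, in terms of
$\Gamma$ only, so that $\phi\le v$. Both conclusions then follow from
$\phi\ge\omega/2$.

\emph{Comparison.} We have $\phi<v$ for $t=0$ and for $|x|=R$. Consider a first
touching point. There $v+\e\le\omega<1$.

Suppose that the point is not inner, so that $\nabla\phi\ne0$. If $v+\e=0$,
then $\mu=0$, and $v\ge\phi^+\ge\frac12\phi+\frac12\phi^+$ contradicts (iii).
So $v+\e>0$, and $b$ is bounded near the value $v$. If $u$ vanishes at the
point, this forces $q\ge1$, and Lemma \ref{zeros} applies. In any case
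$b(v)\phi_t\ge\cL\phi$. By \eqref{bbounds} and \eqref{Lphi},
$$\frac{c_1\omega^{\bar q}}{2at}\le\cL\phi\le b(v)\phi_t
\le\frac{\Gamma(v+\e)^{\bar q}}{t\,d}\le\frac{\Gamma\omega^{\bar q}}{t\,d}.$$
This is impossible if we fix $a<c_1d/(2\Gamma)$.

Suppose that the point is inner. Then $t>1$, because $v\ge1$ on
$\overline{B_{R_0}}\times[0,1]$. By \eqref{room}, $v\ge\omega/2+2\e$, so that
$u\ne0$ and $b(v)\ge c\Gamma^{-1}\omega^{\bar q-1}$. By \eqref{Lphi} and
\eqref{inner}, for large $\gamma$,
$$\phi_t\le\frac\omega t\Bigl(\frac1d-c\gamma\ell\zeta\Bigr)
\le-\frac{c\gamma}2\,\ell\zeta\,\frac\omega t.$$
On the other hand $b(v)\phi_t\ge-C\ell\zeta\,\omega^{\bar q}/(at)$. For
$x\ne0$ this is \eqref{Lphi}. For $x=0$ it is Lemma \ref{vertex}, with
$2\Lambda/b(v)$ in place of $K$ and $S=m\omega\rho^{-p'}$. The two bounds are
incompatible if we fix $\gamma>C\Gamma/a$.
\end{proof}

\begin{lem}[$t$-\textsf{expansion}]\label{texp}
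Let $d_-<0$ and $\sigma d_+\le p$. Given $k,r\in(0,1]$ and $T>0$, there are
$R,\eta>0$ with the following property. If the base contains $B_R$ and
$u\ge\mu+k$ on $\overline{B_r}\times\{0\}$, then
$$u\ge\mu+\eta\quad\text{in}\quad B_{r/2}\times[0,T\theta_\mu(1)].$$
\end{lem}

\begin{proof}
Write $\Theta=\theta_\mu(1)$. By Lemma \ref{step} and \eqref{theta},
$u\ge\mu+c_0k$ on $\overline{B_{r/2}}\times[0,\tau\Theta]$ with
$\tau=ck^{d_+}r^p$. For $0<k_1\le c_0k$, the function
$$v(x,t)=\frac{u(rx/(2R_0),\tau\Theta t)-\mu}{k_1}\qquad\text{has}\qquad
b(\xi)=C(k,k_1,r)\Bigl(\frac{|\mu+k_1\xi|}{|\mu|+1}\Bigr)^{q-1},$$
and $v\ge1$ on $\overline{B_{R_0}}\times[0,1]$. We first fix a threshold
$\e_1\in(0,1)$, depending on $k,r,T$, below which $\mu$ acts like zero.

\emph{The case $|\mu|\le\e_1$.} If $q+1-p\le0$, then $\theta_\mu(h)\ge c\Theta$
for $\e_1\le h\le1$, with $c$ independent of $\e_1$. We repeat Lemma \ref{step}
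in the same ball. Each step lasts at least $cr^p\Theta$ while the level is
above $\e_1$. So $N=\lceil T/(cr^p)\rceil$ steps suffice, and we set
$\e_1=c_0^Nk$. If $q+1-p>0$, then $d_-<0$ gives $p>2$ and $q>1$. With
$k_1=c_0k$, condition \eqref{bbounds} holds for $\bar q=q$, $\e=\e_1/k_1$ and
$\Gamma=\Gamma(k,r)$. We fix $\e_1$ so small that Lemma \ref{tail}(a) applies
with $T_0=1+T/\tau$.

\emph{The case $|\mu|>\e_1$.} If $p\ge2$, then
$\theta_\mu(h)\ge c(\e_1)\Theta$ for all $h\le1$, and again a bounded number of
steps suffices. If $p<2$, take $k_1=\min\{c_0k,\e_1/2\}$. Then \eqref{bbounds}
holds for $\bar q=1$, $\Gamma=\Gamma(k,r,\e_1)$ and every $\e>0$. Lemma
\ref{tail}(a) applies with $d=2-p$.
\end{proof}

\section{Viscosity Solutions are H\"older Continuous}

\begin{lem}\label{osc}
Under the assumption of Theorem \ref{holder} there are universal $R,T\ge1$ and
$r_1,\eta\in(0,\frac14]$ with the following property. If $u$ is a solution and
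$\mu\le u\le\mu+k$ in $B_{Rr}\times(-T\theta_\mu(k)r^p,0)$, then one of the
inequalities
$$u\ge\mu+\eta k,\qquad u\le\mu+(1-\eta)k$$
holds throughout $B_{r_1r}\times(-r_1\theta_\mu(k)r^p,0)$.
\end{lem}

\begin{proof}
By scaling, $k=r=1$. We measure time in the unit $\Theta=\theta_\mu(1)$.
Passing from $(u,\mu)$ to $(-u,-\mu-1)$ changes $\theta_\mu(1)$ at most by the
factor $2^{|q-1|}$. So for both pairs
\begin{equation}\label{unit}
ch^{d_+}\le\theta_\mu(h)/\Theta\le Ch^{d_-}\qquad(0<h\le1).
\end{equation}
Let $\kappa$ belong to $\alpha_0=2^{-n-2}$ in Lemma \ref{cluster}. Fix a
universal $R_1\ge1$ such that $R_1^p\theta_\mu(h)\ge\Theta$ for
$\kappa/2\le h\le1$.

Let $s_0\le0$ be a time to be chosen. After a possible change of sign,
$u\ge\mu+\frac12$ on a set $E$ which fills at least half of
$B_{R_1}\times(s_0-1,s_0-\frac12)$. Apply Lemma \ref{cluster} in
$D=B_{2R_1}\times(s_0-1,s_0)$. By the choice of $R_1$, the paraboloid stays in
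$D$ up to the time $s_0$. In view of \eqref{unit},
\begin{equation}\label{core}
u\ge\mu+k_0\quad\text{on}\quad\overline{B_{r_0}}(y)\times[s_0-\tfrac14,s_0),
\end{equation}
where $|y|<R_1$, and $k_0,r_0\in(0,1)$ are universal and independent of $s_0$.

If $d_-\ge0$, take $s_0=0$. Now $\theta_\mu(h)\le C\Theta$ for all $h\le1$.
Lemma \ref{xexp} and \eqref{core} give $u\ge\mu+\eta$ in
$B_1\times(-\frac18,0)$.

If $d_-<0$, then $\sigma d_+\le p$. We move the ball in \eqref{core} to the
origin by \eqref{chain}, with $N=\lceil R_1/(\delta_0r_0)\rceil$, starting at
the time $s_0-\frac14$. By \eqref{unit} this takes at most a universal time
$T_1$. Choose $s_0=-T_1-1$. Then $u\ge\mu+c_0^Nk_0$ on $\overline{B_{r_0}}$ at
some time between $-T_1-2$ and $-1$. Lemma \ref{texp} gives $u\ge\mu+\eta$ in
$B_{r_0/2}\times(-1,0)$.

In both cases only a cylinder of universal size was used. This fixes $R$ and
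$T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holder}]
Move a given point of $Q_{1/2}$ to the origin. Start with $\mu_0=-1$, and let
$k_j=2(1-\eta)^j$. Lemma \ref{osc} replaces the interval $[\mu_j,\mu_j+k_j]$ by
$[\mu_{j+1},\mu_{j+1}+k_{j+1}]$, where $|\mu_{j+1}-\mu_j|\le k_j/4$. Hence the
numbers $\theta_j=\theta_{\mu_j}(k_j)$ satisfy $\theta_{j+1}\asymp\theta_j$.
For a small universal $\delta$ it follows by induction that
$$\mu_j\le u\le\mu_j+k_j\quad\text{in}\quad
B_{R\delta^{j+1}}\times\bigl(-T\theta_j\delta^{(j+1)p},0\bigr).$$
Since $\theta_j\ge C^{-j-1}$, this cylinder contains $Q_{\delta_1^{j+1}}$ for a
universal $\delta_1>0$. The oscillation of $u$ over the latter is at most
$2(1-\eta)^j$. The theorem follows, with $\delta_1^\alpha=1-\eta$.
\end{proof}

\section{Harnack's Inequality}

Now $u\ge0$, $\mu=0$, $d=q+1-p$ and $\sigma d<p$. Thus $\theta_0(k)=k^d$.

\begin{lem}\label{spread}
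There is a universal $\chi>0$ with $\chi d<p$ such that for every
$c_*\in(0,1]$ there are $R,T\ge1$ and $\eta>0$ with the following property. Let
$u\ge0$ be a supersolution in $B_R\times(-1,2T)$. Suppose that
$u\ge k=c_*r^{-\chi}$ on $\overline{B_r}(y)\times\{s\}$, where
$r,|y|,|s|<1$. Then $u\ge\eta$ on $B_1\times\{T\}$.
\end{lem}

\begin{proof}
\emph{The case $d\le0$.} Define $\chi$ by $c_0=(1+\delta_0)^{-\chi}$. Apply
Lemma \ref{step} with the radii $r_i=(1+\delta_0)^ir$ and the levels
$c_*r_i^{-\chi}$, until the radius first exceeds $4$. The time spent is at most
$$Cc_*^d\sum_ir_i^{\,p-\chi d}\le C'c_*^d=:T-1.$$
Thus $u\ge c_*8^{-\chi}$ on $\overline{B_4}(y)$ at some time in $(-1,T]$.
Continue with the fixed radius $4$. The levels are now below $1$, so each step
lasts at least $c$, and a bounded number of steps reaches the time $T$.
Finally, $B_1\subset B_2(y)$.

\emph{The case $d>0$.} By Lemma \ref{step}, $u\ge c_0k$ on
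$\overline{B_{r/2}}(y)\times[s,s+\Delta]$ with $\Delta\asymp k^dr^p$. By Lemma
\ref{xexp}, $u(\cdot,s+\Delta/2)>0$ in $B_{R-3}(y)$. The function
$$v(x,t)=\frac1{c_0k}\,u\Bigl(y+\frac{rx}{2R_0},\ s+\frac\Delta2(1+t)\Bigr)$$
satisfies the assumptions of Lemma \ref{tail}(b) with a universal $\Gamma$.
With the resulting universal $\gamma$, set $\chi=(\gamma p-1)/(\gamma d)$. Then
$p-\chi d=1/\gamma$ and $\Delta\asymp c_*^dr^{1/\gamma}$. A large time $T$ for
$u$ corresponds to a time $t_*\ge1$ for $v$, where
$$r\,t_*^\gamma\asymp Z:=(Tc_*^{-d})^\gamma.$$
If $R\ge CZ$, Lemma \ref{tail}(b) gives
$$u(x,T)\ge c\,k\,t_*^{-\gamma\chi}\ge c\,c_*Z^{-\chi}
\quad\text{for }|x-y|\le cZ.$$
The radius $r$ has disappeared. Fix $T$ so that $cZ\ge2$, and then $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{harnack}]
By scaling, $(x_0,t_0)=(0,0)$, $r=1$ and $u(0,0)=1$. We select a point of
almost maximal value, in the manner of \cite{KS}. Put $z_0=(0,0)$. Given
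$z_j=(x_j,t_j)$, let
$$M_j=u(z_j),\qquad r_j=\delta M_j^{-1/\chi},\qquad
u_j(x,t)=\frac{u(x_j+r_jx,\ t_j+M_j^dr_j^pt)}{M_j}.$$
If $u_j>2$ somewhere in $\overline{Q_1}$, let $z_{j+1}$ be the corresponding
point. Then $M_j\ge2^j$. Since $\chi d<p$, both $r_j$ and $M_j^dr_j^p$ decay
geometrically. For a small universal $\delta$, the sets corresponding to
$D=B_2\times(-2,1)$ therefore all lie in $B_{1/2}\times(-\frac12,\frac12)$,
where $u$ is bounded. So the process stops, and for some $j$ the solution $u_j$
satisfies
$$u_j(0,0)=1,\qquad u_j\le2\ \text{ in }\overline{Q_1},\qquad
u_j\ge0\ \text{ in }D.$$

Since $-u_j$ is a supersolution, $v=\frac23(2-u_j)$ has property (P), with a
universal constant, in $Q_1\cap\{v<1\}=Q_1\cap\{u_j>\frac12\}$. By Lemma
\ref{measure} this set has measure at least $\nu$. Use it as $E$ in Lemma
\ref{cluster}, and follow the paraboloid for the time $\frac12\min\{1,h^d\}$.
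We find that $u_j\ge c$ on a closed ball of radius $c$ in a time slice of $D$.
For $u$ this is the hypothesis of Lemma \ref{spread}, with the radius $cr_j$
and the universal constant $c_*=c^{1+\chi}\delta^\chi$. Hence $u\ge\eta$ on
$B_1\times\{T\}$.
\end{proof}

\noindent\textbf{Remark.} For $q=p-1$ the inequality can be chained as for the
Heat Equation, because $N$ steps of radius $r$ cover the distance $Nr$ in the
time $NTr^p$. If $u\ge0$ is a solution in $\Omega\times(0,t_5)$, $\Omega$ is
connected, $\Omega'\Subset\Omega$ and $0<t_1<\dots<t_5$, then
$$\sup_{\Omega'\times[t_1,t_2]}u\le C\inf_{\Omega'\times[t_3,t_4]}u,$$
where $C$ depends only on the sets and on universal constants.

\section{The Conditions are Sharp}

\begin{proof}[Proof of Theorem \ref{sharp}]
In both cases $\sigma=(n-1)H-1>0$. With $r=|x|$ and $e=x/r$, take
$A=a(x,t)\bigl(e\otimes e+H(I-e\otimes e)\bigr)$. If $a$ lies between two
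positive constants, then $A\in\cA$ for suitable $\lambda,\Lambda$. For a radial
function $u>0$, equation \eqref{main} becomes
\begin{equation}\label{rad}
\dd_t(u^q)=a\,\cL_0u,\qquad
\cL_0u=|u_r|^{p-2}\Bigl(u_{rr}+\frac{\sigma+1}{r}u_r\Bigr).
\end{equation}
All the functions below are differentiable in $x$, so (iii) holds. Where $u>0$
and $x\ne0$, they are smooth and $\nabla u\ne0$. Apart from \eqref{rad}, we
thus only have to check (ii) on the axis.

\emph{Failure of the H\"older estimate.} Let $d_-<0$ and $\sigma d_+>p$. We use
the profile from \cite[Section 9]{CHKL}. For $t<0$ let
$$u=V(\rho)=(1+\rho^m)^{-s},\qquad\rho=\frac{r}{(-t)^{1/p}},\qquad
m=\frac p{p-2},\qquad s=\frac{p-2}{q+1-p}>0.$$
Then $|V'|^{p-2}=|sm|^{p-2}\rho^2V^{q-1}$. With $\xi=\rho^m/(1+\rho^m)$,
$$\Phi:=\frac{\rho V''}{V'}+\sigma+1
=(1-\xi)\Bigl(\sigma-\frac p{2-p}\Bigr)
+\xi\Bigl(\sigma-\frac p{q+1-p}\Bigr).$$
Both large parentheses are positive, and \eqref{rad} holds with
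$a=q|sm|^{2-p}/(p\Phi)$. If $p>2$, then $m>1$, $u=1$ on the axis, and
$u(x,t)\to0$ as $t\to0$ for $x\ne0$. If $p<2$, then $u$ vanishes on the axis to
the order $p/(p-1-q)>1$, and $u(x,t)\to1$ for $x\ne0$. In either case $u$ is
constant on the axis, so (ii) holds for $\pm u$. Thus $u$ is a solution, and it
is not uniformly continuous in $Q_{1/2}$.

\emph{Failure of Harnack's Inequality.} Let $d=q+1-p$ and $\sigma d\ge p$. We
adapt two examples known for singular equations in divergence form, cf.\
\cite{DGV,BDGLS}. Let
$$U_\rho=(r^{p'}+\rho^{p'})^{-(p-1)/d},\qquad
\zeta=\frac{\rho^{p'}}{r^{p'}+\rho^{p'}}.$$
The calculation \eqref{radial} with $\ell\equiv1$ gives
$$\cL_0U_\rho=-\Bigl(\frac pd\Bigr)^{p-1}U_\rho^q
\Bigl[(\sigma+p')\zeta+\Bigl(\sigma-\frac pd\Bigr)(1-\zeta)\Bigr].$$
If $\sigma d>p$, the bracket lies between positive constants, and we take
$u=\bigl((1-t)^+\bigr)^{1/d}U_1$. If $\sigma d=p$, we take $u=U_{\exp t}$, for
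which $\dd_t(u^q)=-(qp/d)\zeta u^q$. In both cases \eqref{rad} holds where
$u>0$, with an admissible $a$. On the axis a positive $u$ has a strict maximum
in $x$ and decreases in $t$, so (ii) holds for $\pm u$. Hence $u\ge0$ is a
solution in all of $\R^{n+1}$, with $u(0,0)=1$ and $u(0,t)\to0$ as
$t\to\infty$. The conclusion of Theorem \ref{harnack} would give
$u(0,Tr^p)\ge1/C$ for every $r>0$, a contradiction.
\end{proof}

\begin{thebibliography}{BDGLS}
\small

\bibitem[AJ]{AJ} V. Arya, V. Julin, \emph{Harnack inequality for degenerate
fully nonlinear parabolic equations}, arXiv:2506.10608.

\bibitem[BM]{BM} T. Bhattacharya, L. Marazzi, \emph{A strong minimum principle
and large time asymptotics for viscosity solutions to a class of doubly
nonlinear possibly degenerate parabolic equations}, arXiv:2202.10592.

\bibitem[BDGLS]{BDGLS} V. B\"ogelein, F. Duzaar, U. Gianazza, N. Liao,
C. Scheven, \emph{H\"older continuity of the gradient of solutions to doubly
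non-linear parabolic equations}, arXiv:2305.08539.

\bibitem[BDL]{BDL} V. B\"ogelein, F. Duzaar, N. Liao, \emph{On the H\"older
regularity of signed solutions to a doubly nonlinear equation}, J. Funct.
Anal. 281 (2021).

\bibitem[CHKL]{CHKL} F. M. Cassanello, E. Henriques, L. Kurki Sch\"atzler,
N. Liao, \emph{Critical regularity for doubly nonlinear equations},
arXiv:2612.12355.

\bibitem[CS]{CS} H. A. Chang-Lara, M. S. Santos, \emph{H\"older regularity for
non-variational porous media type equations}, arXiv:2108.00464.

\bibitem[DGV]{DGV} E. DiBenedetto, U. Gianazza, V. Vespri, \emph{Harnack's
Inequality for Degenerate and Singular Parabolic Equations}, Springer, 2012.

\bibitem[GPV]{GPV} V. A. Galaktionov, L. A. Peletier, J. L. V\'azquez,
\emph{Asymptotics of the fast-diffusion equation with critical exponent},
SIAM J. Math. Anal. 31 (2000).

\bibitem[J]{J} P. Juutinen, \emph{On the definition of viscosity solutions for
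parabolic equations}, Proc. Amer. Math. Soc. 129 (2001).

\bibitem[KS]{KS} N. V. Krylov, M. V. Safonov, \emph{A property of the solutions
of parabolic equations with measurable coefficients}, Izv. Akad. Nauk SSSR
Ser. Mat. 44 (1980).

\bibitem[KuS]{KuS} T. Kurkinen, J. Siltakoski, \emph{Intrinsic Harnack's
inequality for a general nonlinear parabolic equation in non-divergence form},
Potential Anal.

\bibitem[LPS]{LPS} P. Lindqvist, M. Parviainen, J. Siltakoski,
\emph{Nonnegative viscosity and weak solutions to Trudinger's parabolic
equation}, arXiv:2610.09905.

\bibitem[OS]{OS} M. Ohnuma, K. Sato, \emph{Singular degenerate parabolic
equations with applications to the $p$-Laplace diffusion equation}, Comm.
Partial Differential Equations 22 (1997).

\bibitem[S]{S} O. Savin, \emph{Small perturbation solutions for elliptic
equations}, Comm. Partial Differential Equations 32 (2007).

\bibitem[T]{T} N. S. Trudinger, \emph{Pointwise estimates and quasilinear
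parabolic equations}, Comm. Pure Appl. Math. 21 (1968).

\bibitem[W]{W} L. Wang, \emph{On the regularity theory of fully nonlinear
parabolic equations I}, Comm. Pure Appl. Math. 45 (1992).

\end{thebibliography}
\end{document}
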